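# A Kazhdan–Lusztig equivalence for the Yangian double

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra, the level $k$ modules of the centrally extended Yangian double that are locally finite over the Yangian are shown to be equivalent to the locally finite modules of Lusztig's quantum loop algebra. The shifted level $k+h^\vee$ is either not rational, or negative rational with finitely many values of the resulting root of unity excluded.

## 1. Introduction

The quantum double of Drinfeld's Yangian $Y(\mathfrak g)$ [D] deforms the loop algebra of $\mathfrak g$. Its central extension was found by Iohara and Kohno [IK] and by Khoroshkin [Kh]. In [IK], level 1 modules for $\mathfrak{gl}_2$ are built from bosons. A general representation theory, and a counterpart of the Frenkel–Reshetikhin theory [FR], are posed there as problems. For affine Lie algebras the central result of this kind is the theorem of Kazhdan and Lusztig [KL]. It identifies a category of level $k$ modules with the finite dimensional modules of a quantum group.

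In this article we prove the corresponding theorem for the Yangian double. We take $\hbar=1$ and evaluate the matrix $T^-(v)$ at complex numbers $v$, so that the second half of the double is the finite dual of the Yangian. We show that taking twisted coinvariants is an equivalence from level $k$ modules to modules over the quantum *loop* algebra (Theorem 2.2). At negative rational level, $q$ is a root of unity and divided powers appear. The classification of irreducible modules and a rigid tensor product follow (Corollary 2.3).

The closest earlier work is that of Gautam and Toledano Laredo. For $q$ not a root of unity, they turn non-congruent Yangian modules into modules over the quantum loop algebra [GT1]. They also give this functor a meromorphic tensor structure, which they regard as a meromorphic form of the Kazhdan–Lusztig equivalence [GT2], [GTW]. We rely on these results, which treat neither modules of the double nor roots of unity. In type $A$, Varagnolo and Vasserot [VV] obtained a parallel equivalence between double affine Hecke algebras and affine Schur algebras. The differential equation of Section 4 is a restriction of the trigonometric Casimir connection, whose compatibility with the qKZ equation is due to Tarasov–Varchenko [TV] and Toledano Laredo [TL]. The idea of deducing an equivalence from rigidity comes from [KL].

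Section 2 defines the algebra and states the results. Section 3 collects facts on finite dimensional modules. We construct the functor in Section 4, study fusion in Section 5, and finish the proof in Section 6. Remarks are left to Section 7.

## 2. The algebra $\mathcal DY_k(\mathfrak g)$

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$ and simple roots $\alpha_i$. Short roots have square length 2. Set
$$d_i=(\alpha_i,\alpha_i)/2,\qquad r=\max d_i,\qquad \eta=rh^\vee/2 .$$
Let $Y$ be the Yangian with $\hbar=1$. Its currents $\xi_i(u),x_i^\pm(u)$, coproduct $\Delta$ and shift automorphisms $\tau_s$ are those of [GTW]. Let $\mathcal C$ be the category of finite dimensional $Y$-modules, and put $V(s)=\tau_s^*V$. The dual $Z^\vee$ has evaluation map $Z^\vee\otimes Z\to\mathbf 1$. The square of the antipode is $\tau_{-2\eta}$, so $Z^{\vee\vee}=Z(-2\eta)$. For $k\in\mathbb C$ set
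$$\kappa=r(k+h^\vee),\qquad q=e^{\pi i/\kappa}.$$

**Definition 2.1.** $\mathcal DY_k(\mathfrak g)$ is generated by $Y$ and the entries of matrices $L_Z\in\operatorname{End}Z\otimes\mathcal DY_k(\mathfrak g)$, for $Z\in\mathcal C$. The relations say that $L_Z$ is natural in $Z$, that $L_{\mathbf 1}=1$, and that
$$L_{Z\otimes Z'}=\overset{1}{L}_Z\overset{2}{L}_{Z'},\qquad L_Z\,\Delta(y)=(\tau_{rk}\otimes1)\Delta^{op}(y)\,L_Z\quad(y\in Y).$$
We write $\mathcal O_k$ for the category of its modules on which $Y$ acts locally finitely.

For $\mathfrak{sl}_2$ put $T^-(v)=L_{\mathbb C^2(v-k/2)}$. The last relation becomes
$$R(u-v-\tfrac k2)\overset1T{}^+(u)\overset2T{}^-(v)=\overset2T{}^-(v)\overset1T{}^+(u)R(u-v+\tfrac k2).$$
This is the relation of [IK], with the scalar factor of $R$ appropriate to $\mathfrak{sl}_2$.

The entries of the $L_Z$ span the finite dual $Y^\circ$. As for any Drinfeld double twisted by an automorphism (cf. [PS]), multiplication $Y^\circ\otimes Y\to\mathcal DY_k(\mathfrak g)$ is bijective. On a module $M$, the flip composed with $L_Z$ is a $Y$-isomorphism
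$$\sigma_Z:Z\otimes M\to M\otimes Z(rk).$$
For $V\in\mathcal C$ let $I(V)=\mathcal DY_k(\mathfrak g)\otimes_YV=Y^\circ\otimes V$. It is spanned by the images of the $Y$-linear maps
$$Z\otimes V\otimes Z(\kappa)^\vee\to I(V),\qquad z\otimes v\otimes f\mapsto(f\otimes1)L_Z(z\otimes v).\tag{2.1}$$
Thus $I:\mathcal C\to\mathcal O_k$ is exact, and $\operatorname{Hom}(I(V),M)=\operatorname{Hom}_Y(V,M)$.

Let $U$ be Lusztig's modified form, with divided powers, of the quantum loop algebra of $\mathfrak g$ [L], specialized at $q$. Let $\mathcal D$ be the category of its finite dimensional unital modules. We write $\widehat{\mathcal C},\widehat{\mathcal D}$ for the categories of locally finite modules.

Let $n_{\mathfrak g}$ be the largest coefficient of a simple root in the weights $\omega_i-w_0\omega_i$. Call $k$ *allowed* if
$$\kappa\notin\mathbb Q_{\ge0},\qquad q^j\ne1\quad\text{for }1\le j\le rh^\vee\max(2,n_{\mathfrak g}).\tag{2.2}$$
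Every $k\notin\mathbb Q$ is allowed. Fix an allowed $k$, together with:

* an element $\chi\in\mathfrak h$ such that the $\alpha_i(\chi)$ are positive and linearly independent over $\mathbb Q(\kappa)$;
* a $\mathbb Q$-linear map $\varphi:\mathbb C\to\mathbb R$ with $\varphi(1)=1$ and $\varphi(\kappa)<0$.

The space of *coinvariants* $F(M)$ is the quotient of $M$ by the images of all entries of all the matrices $L_Z-e^\chi|_Z\otimes 1$.

Let $V_i(a)$ be the fundamental module on whose highest vector $\xi_i(u)$ acts by $(u-a+d_i/2)/(u-a-d_i/2)$. Set
$$T(z)=V_{i_1}(z_1)\otimes\dots\otimes V_{i_n}(z_n).$$
Call $z$ *reduced* if $\varphi(z_1)\ge\dots\ge\varphi(z_n)>\varphi(z_1+\kappa)$. Any $z$ becomes reduced after reordering and changing the $z_j$ modulo $\kappa\mathbb Z$.

**Theorem 2.2.** *Let $k$ be allowed. Then $F(M)$ carries a natural action of $U$, and*
$$F:\mathcal O_k\longrightarrow\widehat{\mathcal D}$$
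*is an equivalence. For reduced $z$, it sends $I(T(z))$ to the local Weyl module with spectral parameters $(i_j,e^{2\pi iz_j/\kappa})$.*

Since $F(I(V))=V$ as a vector space, we obtain the following.

**Corollary 2.3.** *Let $k$ be allowed.*

1. *Every $I(V)$ has finite length, and the vacuum module $I(\mathbf 1)$ is irreducible.*
2. *The irreducible objects of $\mathcal O_k$ are the heads of the $I(T(z))$ with $z$ reduced. They are classified by the multisets $\{(i_j,z_j\bmod\kappa\mathbb Z)\}$.*
3. *Taking coinvariants is exact and faithful.*
4. *The objects of finite length form a rigid tensor category.*

We shall define functors on $\mathcal O_k$ through a universal property. A *trace* is a linear functor $\mathcal P$ on $\mathcal C$ with natural isomorphisms
$$t_{X,V}:\mathcal P(X\otimes V)\to\mathcal P(V\otimes X(\kappa)),\qquad t_{X\otimes X',V}=t_{X',V\otimes X(\kappa)}\,t_{X,X'\otimes V}.$$

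**Lemma 2.4.** *$I$ is a trace. For a Grothendieck category $\mathcal E$, composition with $I$ is an equivalence from functors $\mathcal O_k\to\mathcal E$ having a right adjoint to right exact traces $\mathcal C\to\mathcal E$. Coinvariants correspond to the forgetful functor with*
$$t_{X,V}(x\otimes v)=v\otimes e^\chi x.\tag{2.3}$$

*Proof.* The assignment $M\mapsto\operatorname{Hom}_Y(-,M)$ identifies $\widehat{\mathcal C}$ with the left exact contravariant functors on $\mathcal C$. Put $X'=X^\vee(2\eta)$. Then
$$\operatorname{Hom}(X\otimes V,M)=\operatorname{Hom}(V,X'\otimes M),\qquad\operatorname{Hom}(V\otimes X(\kappa),M)=\operatorname{Hom}(V,M\otimes X'(rk)).$$
By Yoneda's lemma, a trace structure on $\operatorname{Hom}_Y(-,M)$ is the same as a multiplicative family $\sigma_{X'}$. So $\mathcal O_k$ is the category of left exact contravariant traces, and $I$ is a trace.

A right exact trace $\mathcal P$ therefore defines a functor $\mathcal E\to\mathcal O_k$, $E\mapsto\operatorname{Hom}(\mathcal P(-),E)$. Its left adjoint is defined on $I(V)$, with value $\mathcal P(V)$. It is then defined everywhere, because every object is a cokernel of a map between sums of induced modules. This inverts composition with $I$. Finally, replacing $L_{X'}$ by $e^\chi$ in $\sigma_{X'}^{-1}$ gives (2.3). ∎

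## 3. Finite dimensional modules

"Very general" means outside a countable union of proper analytic subsets. A module with one dimensional top weight space is *cyclic* if that space generates it. It is *cocyclic* if every nonzero submodule contains that space.

**Lemma 3.1.** *Let $M_t,M'_t$ be holomorphic families of such modules, with top vectors $v,v'$, which are irreducible and isomorphic for very general $t$. Then the isomorphism with $v\mapsto v'$ is meromorphic in $t$. It is holomorphic and invertible wherever both modules are cyclic, both are cocyclic, or one is irreducible.*

*Proof.* If $M_{t_0}$ has a basis $u_av$, the map is $u_av\mapsto u_av'$ near $t_0$, so it is holomorphic. It is onto if $M'_{t_0}$ is cyclic, and injective if $M_{t_0}$ is irreducible. The other cases follow by inverting or transposing. ∎

### 3.1. Fundamental modules and $R$-matrices

Put $S=\frac12\mathbb Z\cap(0,\eta]$. We use the following known facts.

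**(A)** ([FM], transferred to $Y$ by [GT1]; [GW] for the poles.) The $q$-character of $V_i(a)$ is a sum of monomials $Y_{i,a}\prod A_{j,b}^{-1}$. All the $A_{j,b}$ and $Y_{j,b}$ that occur have $b-a\in S\cup\{0\}$. In each monomial other than $Y_{i,a}$, the variables $Y_{j,b}$ with largest $b-a$ have negative exponents. We have $V_i(a)^\vee\cong V_{i^*}(a-\eta)$. The poles of $\xi_j(u)^{\pm1}$ and $x_j^\pm(u)$ on $T(z)$ lie in
$$\Sigma(z)=\bigcup_l\Big(z_l+\big(\tfrac12\mathbb Z\cap[-\tfrac r2,\eta+\tfrac r2]\big)\Big).$$

**(B)** ([Ta], [GW].) $T(z)$ is cyclic if $z_l-z_j\notin S$ for all $j<l$. It is cocyclic if $z_j-z_l\notin S$ for all $j<l$.

**(C)** ([GTW], [GT2].) Let $\otimes_D$ be the Drinfeld tensor product. There is a natural isomorphism
$$P_{X(s),V}:X(s)\otimes_DV\to X(s)\otimes V,$$
rational in $s$, equal to 1 plus terms that lower the weight of the first factor. There are natural meromorphic braidings
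$$c_{X(s),V}=\mathrm{flip}\circ R(s)=P_{V,X(s)}\circ\mathrm{flip}\circ R^0(s)\circ P_{X(s),V}^{-1}.$$
They satisfy the cabling identities and are invariant under simultaneous shifts. The factor $R^0(s)$ preserves each product $X_\mu\otimes V_\nu$ of weight spaces. We use the resummation $R^\downarrow$ if $\operatorname{Re}\kappa\le0$, and $R^\uparrow$ otherwise. For large $s$ in a sector around $\mathbb R_{>0}\kappa$, $R^0(s)$ is then holomorphic and invertible, and equals $1+(\mu,\nu)/s+O(s^{-2})$ on $X_\mu\otimes V_\nu$.

### 3.2. Weyl modules

Let $B$ be $Y$ or $U$. Let $\Lambda$ be a finite set of dominant weights, closed downwards, and let $\lambda$ be maximal in $\Lambda$. Put $d(\lambda)=\prod_i(\dim V_i(0))^{\lambda_i}$. There is a quotient $B_\Lambda$ with weight idempotents $1_\mu$ such that:

**(D)** The finite dimensional $B_\Lambda$-modules are the finite dimensional $B$-modules whose weights are conjugate to elements of $\Lambda$. We have $B_\Lambda/(1_\lambda)=B_{\Lambda\setminus\lambda}$. The algebra $A_\lambda=1_\lambda B_\Lambda1_\lambda$ is the coordinate ring of the space of Drinfeld polynomials of degrees $\lambda_i$. The modules $\mathbb W=B_\Lambda1_\lambda$ and $\mathbb W'=1_\lambda B_\Lambda$ are free of rank $d(\lambda)$ over $A_\lambda$.

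For $Y$, divide by the ideal generated by the elements of $U(\mathfrak h)$ that vanish on the conjugates of $\Lambda$. Then $\operatorname{gr}\mathbb W$ is a quotient of the global Weyl module of $\mathfrak g[t]$. The latter has $d(\lambda)$ generators over its ring of symmetric polynomials [CP], [Na], [BN]. The irreducible $T(z)$ provide a dense set of characters of that ring, with fibres of dimension $d(\lambda)$. This gives (D); the argument for $\mathbb W'$ is the same.

For $U$, divide by the span of the canonical basis elements in cells outside $\Lambda$. By [BN, §6] (see also [N2]), the cell $\lambda$ has a basis $G(b)\,s\,G(b')^\#$. Here $b,b'$ run through a set of $d(\lambda)$ elements, and $s$ runs through the irreducible characters of $\prod GL_{\lambda_i}$. This gives (D), already over $\mathbb Z[q^{\pm1}]$, except for the first sentence.

To check that sentence, let $M$ have weights conjugate to elements of $\Lambda$, and let $v\in M$ be a weight vector. The map $u\mapsto uv$ factors through a tensor product of a lowest and a highest weight module, compatibly with canonical bases [L, Ch. 25, 31]. Suppose that $G(b)v\ne0$ for some $b$ in a cell outside $\Lambda$. Choose such a $b$ with weight of maximal length. For an affine node $i$ put $n=|\langle h_i,\operatorname{wt}b\rangle|$.

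Consider the basis elements of these cells that have weight in $\operatorname{wt}b+\mathbb Z\alpha_i$ and lie on $i$-strings of length $>n$. They are generated by elements of longer weight, so they kill $v$. Hence $b$ is an end of its string. Modulo those elements, $G(b)$ is a divided power applied to the other end, so that end does not kill $v$ either. Iterating, $b$ is extremal. But extremal elements of the cell $\mu$ have weights conjugate to $\mu$ [K1, §9], [BN]. This is a contradiction.

A point of $\operatorname{Spec}A_\lambda$ is a multiset $\pi$ of spectral parameters. Put
$$W(\pi)=\mathbb W\otimes_{A_\lambda}\mathbb C_\pi,\qquad\nabla(\pi)=(\mathbb C_\pi\otimes_{A_\lambda}\mathbb W')^*.$$
The first is the local Weyl module. By (B), $T(z)$ is a local Weyl module whenever $\varphi(z_1)\ge\dots\ge\varphi(z_n)$.

### 3.3. The functor of Gautam and Toledano Laredo

We let the step vary and call it $p$. For step $p$, the algebra $U$ has parameter $e^{\pi i/p}$. Let $g_i^\pm(u)$ be the Weierstrass regularization of $\prod_{m\ge1}\xi_i(u\pm mp)$, so that
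$$g_i^\pm(u)\xi_i(u)=g_i^\pm(u\mp p).\tag{3.1}$$
Suppose that the poles of the currents on $V$ are *non-congruent*: no two differ by a nonzero element of $p\mathbb Z$. Set
$$\psi_i(u)=g_i^+(u)\xi_i(u)g_i^-(u),\qquad \mathcal X^\pm_{i,m}=\frac{(d_i/p)!}{\sqrt{d_i}}\oint e^{2\pi imu/p}g_i^\pm(u)x_i^\pm(u)\frac{du}{2\pi i}.\tag{3.2}$$
The contour surrounds these poles and none of their other translates.

**(E)** ([GT1].) For $p\notin\mathbb Q$, these are the Drinfeld generators of a $U$-module $\Gamma(V)$, natural in $V$. The module $\Gamma(V_i(a))$ is fundamental, and we call $e^{2\pi ia/p}$ its spectral parameter.

**(F)** ([GT2, §§2, 7], [GTW, §9].) There is a natural meromorphic isomorphism
$$P\circ\mathcal J(s)\circ\mathscr R^-:\ \Gamma(X(s))\otimes\Gamma(V)\to\Gamma(X(s)\otimes V).$$
Here $\mathcal J(s)$ is the Weierstrass regularization of $\prod_{m\ge1}R^0(s+mp)$, and $\mathscr R^-$ is the unipotent twist from the standard to the Drinfeld tensor product of $U$-modules.

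**(G)** ([FM], [K2], [C].) If $e^{\pi i/p}$ is transcendental, (B) holds for tensor products of the $\Gamma(V_{i_j}(z_j))$, with $S+p\mathbb Z$ in place of $S$.

A *thick module* is one of the form $T(z+y)$ with coefficients in $\mathbb C[y_1,\dots,y_n]/(y)^e$. For very general $s$ and $p$, the operators of (C), (E), (F) on a thick module are the Taylor expansions in $z$ of those on $T(z)$. Indeed, $P$ and $\mathscr R^-$ are the unique unipotent matrices that block-diagonalize the Cartan currents. The other operators are given by contour integrals and convergent products.

**Lemma 3.2.**

1. *If $\Sigma(z)$ is non-congruent, then the operators (3.2), together with the weight projections, have the same invariant subspaces in $T(z)$ as $Y$.*
2. *For very general $z$, and for all $z$ if $n=1$, the action of $U$ on $\Gamma(T(z))$ is holomorphic in $p$ at $\kappa$. Its value there is irreducible.*

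*Proof.* (1) A $Y$-submodule is clearly invariant. Conversely, take a subspace invariant under (3.2). The rational function $\xi_i'\xi_i^{-1}$ is the sum of the principal parts of $\psi_i'\psi_i^{-1}$ on $\Sigma(z)$. So it preserves the subspace, and then so do $\xi_i$ and $g_i^\pm$. Polynomials in $e^{2\pi iu/p}$ have arbitrary jets on $\Sigma(z)$, so the principal parts of $g_i^\pm x_i^\pm$ preserve it. Since $g_i^\pm$ is regular and invertible on $\Sigma(z)$, so does $x_i^\pm$.

(2) By (2.2) and $\eta+r\le2\eta$, the set $\Sigma(z)$ is non-congruent at $p=\kappa$. So the lattice $T(z)\otimes\mathbb C\{p-\kappa\}$ is stable under the Drinfeld generators. Its reduction is irreducible by (1) and (B). The image of the integral form of $\mathbb W$ is a second lattice, stable under all of $U$. Rescale it so that it lies in the first and has nonzero image in the reduction. By Nakayama's lemma the two lattices coincide. ∎

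### 3.4. Extensions

The next lemma is a standard consequence of a cell structure (cf. [KX]). Ext groups are taken among locally finite modules.

**Lemma 3.3.** *Let $B$ be $Y$ or $U$.*

1. *The bimodule $B^\circ$ of matrix coefficients has an ascending filtration that starts with $\mathbb C$, and whose other quotients are of the form $\nabla(\pi)\otimes W(\pi)^*$ with $\pi\ne\emptyset$.*
2. *$\operatorname{Ext}^\bullet(W(\pi'),\nabla(\pi))=0$ for $\pi'\neq\pi$, and $\operatorname{Ext}^\bullet(\mathbf 1,\mathbf 1)=\mathbb C$.*
3. *Every $V\in\mathcal C$ is a subquotient of a finite sum of thick modules.*

*Proof.* Write $A=A_\lambda$. For a finite $A$-module $E$, let $E^\circ$ consist of the functionals that vanish on $\mathfrak aE$ for some ideal $\mathfrak a$ of finite codimension. This functor is exact by the Artin–Rees lemma.

Some $W(\pi)$ of weight $\lambda$ is irreducible, by (B) or Lemma 3.2. So the map $\mathbb W\otimes_A\mathbb W'\to\operatorname{End}_A\mathbb W$, between free modules of equal rank, is injective. Hence the ideal $\mathfrak J=(1_\lambda)$ is isomorphic to $\mathbb W\otimes_A\mathbb W'$, and each element of $\mathfrak J^\circ$ is the restriction of a sum of matrix coefficients of some $\mathbb W/\mathbb W\mathfrak a$. We get an exact sequence
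$$0\to B^\circ_{\Lambda\setminus\lambda}\to B_\Lambda^\circ\to\mathfrak J^\circ\to0.\tag{3.3}$$
This gives (1). Replacing $\operatorname{End}_A\mathbb W$ by $\operatorname{End}_{\mathbb C[z]}T(z)$ shows that coefficients of thick modules span $Y^\circ$, which gives (3).

We have $\operatorname{Hom}(M,\mathbb W'^\circ)=M_\lambda^*$ for finite dimensional $B_\Lambda$-modules $M$. Thus $\mathbb W'^\circ$ is injective, and (3.3) is an injective resolution. Its last term receives no maps from $B_{\Lambda\setminus\lambda}$-modules. It follows that Ext groups do not depend on $\Lambda$, and so they equal their direct limit, the Ext groups over $B$.

The Koszul resolution of $\mathbb C_\pi$ now gives
$$\operatorname{Ext}^\bullet(M,\nabla(\pi))=\operatorname{Tor}^A_\bullet(\mathbb C_\pi,M_\lambda)^*.$$
This proves (2) unless the weight of $\pi'$ exceeds that of $\pi$. In that case apply the same argument to the dual right modules. ∎

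## 4. Construction of the functor

Formula (3.2) has poles at congruent modules. We remove them by a gauge transformation.

Let $Q\in Y$ be the image of $\chi$ under the linear map $\xi_{i,0}\mapsto\xi_{i,1}-\frac12\xi_{i,0}^2$. For a positive root $\beta$, put $n_\beta=\beta(\chi)$ and choose root vectors with $(e_\beta,f_\beta)=1$. By [GTW],
$$\tau_sQ=Q+s\chi,\qquad\Delta Q=Q\otimes1+1\otimes Q-\sum_\beta n_\beta f_\beta\otimes e_\beta .$$
For $0<x<1$ consider the equation
$$p\,x\frac{dw}{dx}=-A(x)w,\qquad A(x)=Q-\sum_\beta\frac{n_\beta x^{n_\beta}}{1-x^{n_\beta}}f_\beta e_\beta.\tag{4.1}$$
We have
$$\Delta A(x)=A(x)\otimes1+1\otimes A(x)-\sum_\beta n_\beta\frac{f_\beta\otimes e_\beta+x^{n_\beta}e_\beta\otimes f_\beta}{1-x^{n_\beta}}.\tag{4.2}$$
Write $A(x)=\sum A_mx^m$, with $m\in\sum_i\mathbb Z_{\ge0}\alpha_i(\chi)$. For very general $p$, equation (4.1) has a weight preserving fundamental solution $\Xi_V(x)x^{-Q/p}$ on $V$, where
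$$\Xi_V=\sum\Xi_mx^m,\qquad\Xi_0=1,\qquad(mp+\operatorname{ad}Q)\,\Xi_m=-\sum_{m'>0}A_{m'}\Xi_{m-m'}.\tag{4.3}$$
Let $\Psi_V$ be the value of this solution at $x=e^{-1}$. The operator in (4.3) has inverse $O(1/m)$ for large $m$. By the usual majorant argument, $\Psi_V$ is meromorphic in the parameters, and it is holomorphic and invertible wherever all the $\Xi_m$ are holomorphic.

Define $\Phi_p(V)$ to be $V$ with the action of $U$ that makes $\Psi_V:\Gamma(V)\to\Phi_p(V)$ an isomorphism. It is natural in $V$ for very general $p$. On $T(z)$, each element of the integral form of $U$ acts meromorphically in $(z,p)\in\mathbb C^n\times\mathbb C^\times$.

**Lemma 4.1.** *For very general $s$ and $p$, formula (2.3) defines an isomorphism $\Phi_p(X(s)\otimes V)\to\Phi_p(V\otimes X(s+p))$.*

*Proof.* Identify both spaces with $X\otimes V$. Put $\chi_1=\chi\otimes1$, and let $Q_0$ be $Q\otimes1+1\otimes Q$ acting on $X(s)\otimes V$. Set
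$$H(s)=\Xi_{X(s)\otimes V}P_{X(s),V},\qquad H'(s)=\Xi_{V\otimes X(s)}P_{V,X(s)}.$$
We claim that
$$x^{-\chi_1}H(s)\,x^{\chi_1}=H'(s+p).\tag{4.4}$$
By (4.2), multiplication by $x^{-\chi_1}$ carries solutions on $X(s)\otimes V$ to solutions on $V\otimes X(s+p)$. Grade operators by $\operatorname{ad}\chi_1$. In (4.2) the coefficient of $x^m$ has degrees $\le m$. By (4.3) the same holds for $H(s)$. So the left side of (4.4) has no negative powers of $x$, and its constant term is 1 plus terms of positive degree.

Both sides of (4.4), multiplied by $x^{-(Q_0+p\chi_1)/p}$, are solutions. Their constant terms are unipotent and conjugate $Q_0+p\chi_1$ to the same operator. For very general $s$ these terms are therefore equal, and (4.4) follows.

It remains to show that the flip $\Gamma(X(s)\otimes_DV)\to\Gamma(V\otimes_DX(s+p))$ is $U$-linear. For $\psi_i$ this is periodicity. By (3.1), the integrands of $\mathcal X^\pm_{i,m}$ on the first module are, up to their common periodic factor,
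$$(g^+x^+)_{X(s)}(u)\otimes g^+_V(u)+g^+_{X(s)}(u-p)\otimes(g^+x^+)_V(u),$$
$$(g^-x^-)_{X(s)}(u)\otimes g^-_V(u+p)+g^-_{X(s)}(u)\otimes(g^-x^-)_V(u).$$
Each term is integrated around the poles of its $x^\pm$. On the second module one finds the same terms, after substituting $u\mapsto u+p$ in those containing $x^\pm_{X(s+p)}$. ∎

Let $\Bbbk$ be the field generated by the $\alpha_i(\chi)$. Call $p$ *ordinary* if $p\notin\Bbbk$ and $e^{\pi i/p}$ is transcendental. All but countably many $p$ are ordinary.

**Lemma 4.2.** *Let $p$ be ordinary and $z$ arbitrary. The action on $\Phi_p(T(z))$ is holomorphic near $(z,p)$. Extend $z$ to all integer indices by $z_{j+n}=z_j+p$. The module is cyclic if $z_l-z_j\notin S$ for all $j<l$, and cocyclic if $z_j-z_l\notin S$ for all $j<l$.*

*Proof.* Choose a $\Bbbk$-linear map $\theta:\mathbb C\to\Bbbk$ with $\theta(1)=0$ and $\theta(p)=1$. Put $\theta_j=\theta(z_j)$. Two moves change the family by a holomorphic isomorphism:

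* the rotation $z\mapsto(z_2,\dots,z_n,z_1+p)$ or its inverse, by Lemma 4.1;
* the exchange of neighbours with $\theta_j\ne\theta_{j+1}$, by (B) and Lemma 3.1.

Neither move changes the relative order of two terms of the extended sequence whose difference is rational. Using them, we sort the sequence $(\theta_j)_{j\in\mathbb Z}$ and cut it at a strict jump. So we may assume
$$\theta_1\le\dots\le\theta_n<\theta_1+1.$$
Then $\Sigma(z)$ is non-congruent, and $\Gamma(T(z))$ is holomorphic.

Grade operators by the eigenvalues $\nu=(\nu_j)$ of $\operatorname{ad}\chi$ on the $n$ factors. Give a term $x^ma$ of degree $\nu$ the height $m+\sum\nu_j\theta_j$. By (4.2), all terms of $A(x)$ have height $\ge0$, and those with $m>0$ have positive height. By (4.3), for $m>0$ the coefficient $\Xi_m$ lies in the $\operatorname{ad}Q$-stable subspace where $m+\sum\nu_j\theta_j>0$. The eigenvalues of $mp+\operatorname{ad}Q$ on this subspace lie in $mp+\sum\nu_jz_j+\Bbbk$. They are nonzero, since $\theta$ is positive on them.

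Thus $\Psi$ is holomorphic and invertible, and $\Phi_p(T(z))\cong\Gamma(T(z))$. Now apply Lemma 3.2(1) and (B). ∎

**Lemma 4.3.** *The coefficients $\Xi_m$ on $T(z)$ have no pole along the hyperplane $p=\kappa$.*

*Proof.* First let $n=1$. A factor $A_{j,b}^{-1}$ contributes $-b\alpha_j(\chi)$ to the eigenvalue of $Q$. By (A), two eigenvalues on one weight space differ by $\sum c_j\alpha_j(\chi)$, where $c_j\in\frac12\mathbb Z$ and $|c_j|\le n_{\mathfrak g}\eta$. If this equalled $m\kappa$ with $m>0$, linear independence would put some nonzero $c_j$ in $\kappa\mathbb Z$. That contradicts (2.2).

For the inductive step write $T(z)=X(s)\otimes V$, where $X$ is fundamental and $V$ has very general parameters. We use the notation of Lemma 4.1. Suppose that $H_m$ is the first coefficient with a pole along $p=\kappa$. Write its leading Laurent coefficient as $P_{X(s),V}C(s)$. By (4.3),
$$(m\kappa+\operatorname{ad}Q_0)C(s)=0.$$
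Since $Q_0$ contains $s\chi_1$, the operator $C(s)$ has degree zero. By the choice of $\chi$, it preserves each $X_\mu\otimes V_\nu$.

Naturality of $\Xi$ and (C) give $R(s)H(s)=H'(s)R^0(s)$. So the corresponding coefficient for $H'$ is $R^0C(R^0)^{-1}$. The degree zero part of (4.4) yields
$$C(s)=R^0(s+\kappa)\,C(s+\kappa)\,R^0(s+\kappa)^{-1}.\tag{4.5}$$

As $s\to\infty$, the inverse of $mp+\operatorname{ad}Q$ tends to the projection onto degree zero followed by the inverse of the degree zero block. Hence $H_m$ tends to the coefficient of $x^m$ in $\Xi_X\otimes\Xi_V$, which is regular at $p=\kappa$. The denominators of $H_m$ are products of linear forms in $s$ and $p$. So $(p-\kappa)^eH_m$, where $e$ is the order of the pole, is holomorphic near $(s,p)=(\infty,\kappa)$. Therefore $C(\infty)=0$.

On $X_\mu\otimes V_\nu$, the products $\prod_{j=1}^NR^0(s+j\kappa)$ converge, after division by scalars, to an invertible matrix. Iterating (4.5) gives $C(s)=0$, a contradiction. ∎

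**Theorem 4.4.** *For every $V\in\mathcal C$, the module $\Phi_p(V)$ is holomorphic at $p=\kappa$. The functor $\Phi=\Phi_\kappa:\mathcal C\to\mathcal D$ is an exact trace with structure maps (2.3). For reduced $z$, $\Phi(T(z))$ is the local Weyl module with parameters $(i_j,e^{2\pi iz_j/\kappa})$.*

*Proof.* By Lemma 4.2, every polar divisor of the action on $\Phi_p(T(z))$ is a hyperplane $p=\mathrm{const}$. By Lemmas 3.2(2) and 4.3, $p=\kappa$ is not one of them. So the action is holomorphic near $\mathbb C^n\times\{\kappa\}$.

Taylor expansion in $z$ gives the first assertion for thick modules. Naturality for very general $p$ extends it to sums and subquotients, hence to $\mathcal C$ by Lemma 3.3(3). The same steps extend Lemma 4.1 to all $X$ and $V$ at $p=\kappa$. Exactness holds because $\Phi$ does not change the underlying spaces.

Let $z$ be reduced. Near $(z,\kappa)$, the integral form of (D) gives a holomorphic family of maps from local Weyl modules to the modules $\Phi_p(T(\cdot))$. Both have dimension $d(\lambda)$. Let $\delta$ be the determinant. At $(z,\kappa)$ the extended sequence $\varphi(z_j)$ is non-increasing, so $z_l-z_j\notin S$ for $j<l$. This condition is open. By Lemma 4.2, $\delta$ has no zero nearby with $p$ ordinary. So if $\delta(z,\kappa)=0$, then $\delta$ vanishes identically on $p=\kappa$. That contradicts Lemma 3.2(2). ∎

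By Lemma 2.4, $\Phi$ defines a functor $F:\mathcal O_k\to\widehat{\mathcal D}$ with $FI=\Phi$. Its underlying space is the space of coinvariants. It has a right adjoint $G$, given by
$$\operatorname{Hom}_Y(V,G(M))=\operatorname{Hom}_U(\Phi(V),M).$$

## 5. Fusion with fundamental modules

For $X\in\mathcal C$ write $X_N=X(N\kappa)$. Let $\mathcal P$ be a trace. For $N$ large, depending on $V$, there are isomorphisms
$$K_N=\mathcal P(c_{X_{N+1},V})^{-1}\circ t_{X_N,V}:\ \mathcal P(X_N\otimes V)\to\mathcal P(X_{N+1}\otimes V).$$
For $\mathcal P=\Phi$ these are the rational qKZ operators with step $\kappa$ and twist $e^\chi$. Let $\mathcal P^X(V)$ be the limit of this system. The maps
$$\mathcal P(X_N\otimes Z\otimes V)\xrightarrow{\,c_{X_N,Z}\,}\mathcal P(Z\otimes X_N\otimes V)\xrightarrow{\ t\ }\mathcal P(X_N\otimes V\otimes Z(\kappa))\tag{5.1}$$
commute with the $K_N$, by cabling, shift invariance and the naturality of $t$. They make $\mathcal P^X$ a trace. Let $\Theta_X:\mathcal O_k\to\mathcal O_k$ correspond to $I^X$ under Lemma 2.4. Thus
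$$\Theta_XI(V)\cong I(X_N\otimes V)\qquad(N\gg0).$$
From now on $X$ is fundamental.

**Theorem 5.1.** $F\circ\Theta_X\cong\Phi(X)\otimes F(-)$.

*Proof.* We must show that the traces $\Phi^X$ and $\Phi(X)\otimes\Phi(-)$ are isomorphic. Note that $\Gamma(X_N)=\Gamma(X)\cong\Phi(X)$ at $p=\kappa$, by Lemmas 3.2 and 4.3. Composing (F) with the matrices $\Psi$, we get for very general $s,p$ a natural isomorphism
$$J_V(s):\Gamma(X(s))\otimes\Phi_p(V)\to\Phi_p(X(s)\otimes V).$$

Take $V=T(z)$. Let $\rho_V(s)$ be the eigenvalue of $R(s)$ on the top vector, and let $j_V(s)$ be the regularized product $\prod_{m\ge1}\rho_V(s+mp)$. On the top vector, $J_V(s)$ is $j_V(s)$ times the top eigenvalue of $e^{Q/p}$ on $X(s)$. Given $z^0$, this scalar is holomorphic and nonzero near $(s,z,p)=(N\kappa,z^0,\kappa)$ for all large $N$.

We claim that $J_V$ is holomorphic and invertible near this point. By Lemma 3.1 it is meromorphic, so it suffices to test a very general point of each divisor through the point. On $p=\kappa$ the target is irreducible, and Lemma 3.1 applies.

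On any other divisor we may assume that $p$ is ordinary. Let $z_0$ be the parameter of $X(s)$. Call a pair $0\le j<l\le n$ *linked* if
$$z_j-z_l=b+mp\quad\text{with }\pm b\in S,\ m\in\mathbb Z.$$
These equations define distinct hyperplanes, so at most one pair is linked. If none is, the target is irreducible by Lemma 4.2.

Otherwise, consider tensor products of the modules $\Gamma(V_{i_a}(z_a))$ in which $j$ stands before $l$ if $m\ge0$, and after $l$ if $m<0$. By (G), such a product is cyclic if $m\ge0,\ b>0$ or if $m<0,\ b<0$. It is cocyclic in the other two cases. Lemma 4.2 gives exactly the same alternatives for $\Phi_p$. By Lemma 3.1, both $\Phi_p(V)$ and $\Phi_p(X(s)\otimes V)$ are isomorphic to products of this kind. If $j=0$ then $m\ge0$, because $N$ is large. So the factor with index 0 may always stand first. Hence the source and target of $J_V$ are both cyclic or both cocyclic. This proves the claim.

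We have
$$j_{V\otimes V'}=j_Vj_{V'},\qquad j_{V(p)}(s)=j_V(s-p)=\rho_V(s)j_V(s).$$
These identities say that, on top vectors, $J$ is compatible with the operators $K$ and with (5.1), formed with step $p$. For products of fundamental modules with very general parameters all the modules involved are irreducible, so the compatibilities hold on all vectors.

As in Theorem 4.4, we now use continuity, Taylor expansion in $z$, and passage to subquotients. This gives isomorphisms $J_V(N\kappa)$ at $p=\kappa$, for every $V\in\mathcal C$ and all large $N$. They are natural in $V$ and compatible with $K_N$ and (5.1). ∎

**Theorem 5.2.** *$\Theta_{X^\vee}$ is left adjoint to $\Theta_X$. The functor $\Theta_X$ is exact, and for $M\in\widehat{\mathcal D}$*
$$R^iG(\Phi(X)\otimes M)\cong\Theta_XR^iG(M)\qquad(i\ge0).\tag{5.2}$$

*Proof.* We first show that $c_{A_m,B}$ is regular and invertible for $A,B\in\{X,X^\vee\}$ and $m\ge1$. For $u\notin\pm S$, the braiding $c_{V_i(u),V_j(0)}$ is a meromorphic scalar times a regular invertible matrix, by (B) and Lemma 3.1. By naturality and cabling, $c_{A^\vee,B}$ is a partial transpose of $c_{A,B}^{-1}$. So if also $u-\eta\notin\pm S$, the order of the scalar for $(i,j)$ at $u$ is minus its order for $(i^*,j)$ at $u-\eta$.

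In our case $u\in m\kappa+\{0,\pm\eta\}$. By (2.2), either $u\notin\frac12\mathbb Z$, or $\kappa<0$ and $u<-\eta$. In both cases we can move $u$ in steps of $\eta$, avoiding $\pm S$, into the half-plane where the chosen resummation is regular and invertible. So the order is zero.

Now let $A^1,\dots,A^n$ be tensor words in $X$ and $X^\vee$. Consider the objects
$$I(A^1_{N_1}\otimes\dots\otimes A^n_{N_n}\otimes V),\qquad N_1\ge\dots\ge N_n\gg0.$$
Let $K^{(j)}$ braid the $j$-th factor to the front, apply $t$, and return that factor to its place by inverse braidings. It raises $N_j$ by one. By the first step, it is defined and invertible whenever the inequalities persist.

Naturality and cabling show that the $K^{(j)}$ commute with each other and with the trace maps in $V$; this is the flatness of the qKZ system. If $N_j=N_{j+1}$, then $K^{(j+1)}K^{(j)}$ is the operator of the single factor $A^j\otimes A^{j+1}$, since the two mutual braidings cancel. For $N_1\gg\dots\gg N_n$, the $K^{(j)}$ are the identifications that define $\Theta_{A^1}\cdots\Theta_{A^n}I(V)$.

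We thus obtain natural, associative isomorphisms $\Theta_{A\otimes B}\cong\Theta_A\Theta_B$ on tensor words, with $\Theta_{\mathbf 1}=\mathrm{id}$. A monoidal functor preserves duality, so $\Theta_{X^\vee}$ is left adjoint to $\Theta_X$. Having both adjoints, $\Theta_X$ is exact.

Let $\varepsilon$ be the counit at $I(\mathbf 1)$. Then $F\Theta_X\varepsilon\cong1\otimes F\varepsilon$ is a split surjection onto $\Phi(X)$. So $F\varepsilon:\Phi(X^\vee)\otimes\Phi(X)\to\mathbf 1$ is nonzero. Both factors are irreducible, and hence $\Phi(X^\vee)\cong\Phi(X)^\vee$. Taking right adjoints in Theorem 5.1 for $X^\vee$ gives (5.2) for $i=0$. The general case follows, because $\Theta_X$ is exact and $\Phi(X)\otimes-$ preserves injective resolutions. ∎

## 6. Proof of the equivalence

**Lemma 6.1.** *Let $\mathcal S$ be a class of objects of $\mathcal C$ with the following properties.*

1. *If two terms of a short exact sequence lie in $\mathcal S$, so does the third.*
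2. *Whether $V\in\mathcal S$ depends only on the isomorphism class of $I(V)$.*
3. *For every multiset $\{(i_j,z_j\bmod\kappa\mathbb Z)\}$, including the empty one, some ordering and choice of representatives has $T(z)\in\mathcal S$.*

*Then $\mathcal S=\mathcal C$.*

*Proof.* Suppose that all irreducible modules of highest weight less than $\lambda$ lie in $\mathcal S$. Then a module $T(z)$ of top weight $\lambda$ lies in $\mathcal S$ exactly when its top composition factor does. So membership does not depend on the order of the factors. It is also unchanged by rotation, since $I$ is a trace. Permutations and rotations change the $z_j$ by arbitrary multiples of $\kappa$. Hence all irreducible modules of highest weight $\lambda$ lie in $\mathcal S$. ∎

The sign of the level enters in the next lemma.

**Lemma 6.2.** *For reduced $z$, possibly empty, $\operatorname{Ext}_Y^\bullet(T(z),I(\mathbf 1)/\mathbf 1)=0$.*

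*Proof.* By (2.1) and Lemma 3.3(1), $I(\mathbf 1)/\mathbf 1$ is filtered by modules $\nabla(\pi)\otimes W(\pi)(\kappa)^\vee$ with $\pi\neq\emptyset$. Ext from a finite dimensional module commutes with direct limits. So we must show that
$$\operatorname{Ext}^\bullet\big(T(z)\otimes W(\pi)(\kappa),\nabla(\pi)\big)=0.$$

By (A), the parameters of every composition factor of a product $T(w)$ have $\varphi$-values in the interval $[\min\varphi(w_j),\max\varphi(w_j)]$. By induction on the highest weight, $T(w)$ lies in the triangulated category generated by the local Weyl modules with $\varphi$-values in this interval. Let $a$ and $b$ be the least and greatest values of $\varphi$ on $\pi$.

*Case 1: $a+\varphi(\kappa)\le\varphi(z_j)$ for all $j$.* The first argument has the form $T(w)\otimes V_i(u)$, where $\varphi(u)=a+\varphi(\kappa)$ and all $\varphi(w_j)\ge\varphi(u)$. We may replace $T(w)$ by a local Weyl module whose $\varphi$-values are at least $\varphi(u)$. The product is then a local Weyl module having $u$ as a parameter. Since $\varphi(u)<a$, it is not $W(\pi)$, and Lemma 3.3(2) applies.

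*Case 2: $a+\varphi(\kappa)>\varphi(z_n)$.* Since $z$ is reduced, $a>\varphi(z_1)$. So all parameters of the first argument have $\varphi$-value less than $b$. We may replace it by local Weyl modules with the same property. None of them is $W(\pi)$, and Lemma 3.3(2) applies again. ∎

*Proof of Theorem 2.2.* Call $V\in\mathcal C$ *good* if the unit
$$I(V)\longrightarrow RG\,\Phi(V)$$
is an isomorphism in $D^+(\mathcal O_k)$. Since $I$ and $\Phi$ are exact,
$$R\operatorname{Hom}(I(V),RG(M))=R\operatorname{Hom}_Y(V,RG(M))=R\operatorname{Hom}_U(\Phi(V),M).$$

*Step 1: $\mathbf 1$ is good.* Let $E$ be the cone of the unit, and let $\mathcal S$ consist of the $V$ with $R\operatorname{Hom}(I(V),E)=0$. For reduced $z$ consider the map
$$\operatorname{Ext}_Y^\bullet(T(z),I(\mathbf 1))\to\operatorname{Ext}_U^\bullet(\Phi(T(z)),\mathbf 1).$$
If $z$ is nonempty, both sides vanish, by Lemma 6.2, Theorem 4.4 and Lemma 3.3(2). If $z$ is empty, both sides are spanned by the identity. So Lemma 6.1 gives $\mathcal S=\mathcal C$. The lowest nonzero cohomology of $E$ would receive a nonzero map from some $I(V)$. Hence $E=0$.

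*Step 2: if $V$ is good and $X$ is fundamental, then $X_N\otimes V$ is good for large $N$.* The higher derived functors vanish by Theorem 5.1 and (5.2). It remains to prove, for every $V'\in\mathcal C$, that
$$F:\operatorname{Hom}(I(V'),\Theta_XI(V))\to\operatorname{Hom}_U(\Phi(V'),\Phi(X)\otimes\Phi(V))\tag{6.1}$$
is bijective. The module $\Theta_{X^\vee}I(V')$ is induced and $V$ is good, so
$$F:\operatorname{Hom}(\Theta_{X^\vee}I(V'),I(V))\to\operatorname{Hom}_U(\Phi(X)^\vee\otimes\Phi(V'),\Phi(V))\tag{6.2}$$
is bijective. By adjunction, the two sides of (6.1) have the same finite dimension.

Suppose that $Fg=0$. Then $F\Theta_{X^\vee}g=0$ by Theorem 5.1. So $F$ kills the map adjoint to $g$, and (6.2) gives $g=0$. Thus (6.1) is bijective.

By Steps 1 and 2 and Lemma 6.1, every $V$ is good.

*Step 3: $G$ is exact.* Let $L\in\mathcal D$ be irreducible. By Theorem 4.4 there is an exact sequence
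$$0\to M\to\Phi(T(z))\to L\to0,$$
in which all composition factors of $M$ have smaller highest weight. For $i\ge1$, $R^iG(L)$ embeds in $R^{i+1}G(M)$, which vanishes by induction on the highest weight. The sequence also shows that $G(L)\ne0$. The functors $R^iG$ commute with direct limits. So $G$ is exact, commutes with sums, and kills no nonzero object.

The unit $\mathrm{id}\to GF$ is an isomorphism on induced modules, and both functors preserve sums and cokernels. It is therefore an isomorphism on all of $\mathcal O_k$. Then $G$ sends the counit to an isomorphism, so the counit is an isomorphism too. The assertion about Weyl modules is part of Theorem 4.4. ∎

## 7. Discussion

We have described the Yangian-finite modules of $\mathcal DY_k(\mathfrak g)$ for every simple $\mathfrak g$ and every allowed level. No grading operator is needed: the modules $I(T(z))$ with $z$ reduced serve as the standard objects. Their composition multiplicities are those of local Weyl modules at $q$. In types $ADE$ these are given, also at roots of unity, by the intersection cohomology of quiver varieties [N1].

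A restriction on the sign of $\kappa$ is necessary. At $k=0$ the trivial module belongs to $\mathcal O_k$, and its coinvariants vanish. On the other hand, we do not expect the bound on the order of $q$ in (2.2) to be sharp. It is used only in Lemmas 3.2 and 4.3 and Theorem 5.2. The finitely many excluded roots of unity are not treated here.

It is natural to expect a derived equivalence at positive rational level. One may also expect an analogue of Theorem 2.2 relating the quantum affine algebra at level $k$ to the elliptic quantum group. We prove neither here.
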